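\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{cite}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Least energy Faddeev knots of large charge]{Existence and asymptotics of least energy\\ Faddeev knots of large Hopf charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pour le mod\`ele de Faddeev sur $\R^3$, l'\'energie minimale de charge de Hopf
$Q$ est \'equivalente \`a $T|Q|^{3/4}$, o\`u $T$ est donn\'e par un probl\`eme de
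minimisation \`a h\'elicit\'e fix\'ee. Tout entier se trouve \`a distance born\'ee
d'une charge pour laquelle le minimum est atteint.
\vskip3pt \noindent
For the Faddeev model on $\R^3$, the least energy of Hopf charge $Q$ is
asymptotic to $T|Q|^{3/4}$, where $T$ is given by a minimization problem at
fixed helicity. Every integer lies within a bounded distance of a charge for
which the least energy is attained.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the existence and the asymptotic behaviour of least energy
configurations of the Faddeev functional \cite{FN},
\begin{equation}
\label{faddeev}
E(u)=\int_{\R^3}e(u),\qquad e(u)=|Du|^2+|B_u|^2,\qquad u:\R^3\to S^2.
\end{equation}
Here $B_u=(u\cdot\partial_2u\times\partial_3u,\
u\cdot\partial_3u\times\partial_1u,\ u\cdot\partial_1u\times\partial_2u)$
represents the pull-back of the area form, and $2|B_u|\leq|Du|^2$. Other positive
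coupling constants reduce to these by a change of units. We work in the spaces
\begin{gather*}
X=\big\{u\in H^1_{\rm loc}(\R^3;S^2):\,E(u)<\infty\big\},\\
Y=\big\{B\in L^1\cap L^2(\R^3;\R^3):\,\dvg B=0\big\}.
\end{gather*}
The helicity of $B\in Y$ is
$$
H(B)=\frac1{16\pi^2}\int_{\R^3}A[B]\cdot B,\qquad A[B]=\curl(-\Delta)^{-1}B.
$$
If $u\in X$, then $B_u\in Y$ and $Q(u)=H(B_u)$ is an integer, the Hopf charge. A
Faddeev knot of charge $Q$ is a map which attains
$$
I(Q)=\inf\big\{E(u):\,u\in X,\ Q(u)=Q\big\},
$$
and $\cS\subset\Z$ denotes the set of charges for which one exists.

The growth of $I$ is known up to constants,
\begin{equation}
\label{growth}
c|Q|^{3/4}\leq I(Q)\leq C|Q|^{3/4}.
\end{equation}
The lower bound is due to Vakulenko and Kapitanskii \cite{VK} and the upper bound
to Lin and Yang \cite{LY}. Rivi\`ere \cite{R} had obtained the same law for the
$3$-energy on $S^3$. Numerical experiments \cite{S} suggest that
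$I(Q)/|Q|^{3/4}$ is nearly constant, but to our knowledge it was not known
whether this ratio converges.

The closest earlier work on existence is again \cite{LY}, see also
\cite{LY2,HLY}. There \eqref{growth} is combined with concentration-compactness
to prove that $\cS$ is infinite. It is also known that $\pm1\in\cS$ \cite{LY2}.
The argument produces an element of $\cS$ in each interval $[N,CN]$, hence about
$\log N$ elements below $N$. On a closed three-manifold nothing escapes to
infinity and all classes contain minimizers \cite{AK}. For a sharp result on
$S^3$ we refer to \cite{WZ}. For the related Skyrme model on $\R^3$, attraction
between distant solitons is proved in \cite{MSS}, under a regularity assumption
and a restriction on their multipole orders. We shall need no information of
this kind.

\subsection{Main result in the case of finite charge}

Fix $p\in S^2$. For a planar map $v$ let $J_v=v\cdot\partial_1v\times\partial_2v$
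and $e(v)=|Dv|^2+J_v^2$. Given $L>0$ and $d\in\Z$, let $\cV(L,d)$ be the set of
maps $v\in H^1((0,L)^2;S^2)$ with $v=p$ on the boundary, $J_v\in L^2$ and
$\int J_v=4\pi d$. For $\beta\in\R$ we set
\begin{equation}
\label{defW}
W(\beta)=\inf\Big\{\frac1{L^2}\int_{(0,L)^2}e(v):\
v\in\cV(L,d),\ \ 4\pi d=\beta L^2\Big\},
\end{equation}
the infimum being over $L$, $d$ and $v$. Consider the problem
\begin{equation}
\label{P}
\tag{$P$}
\text{minimize }\ \cW(B)=\int_{\R^3}W(|B|)\quad
\text{among $B\in Y$ with $H(B)=1$},
\end{equation}
and call $T$ its infimum.

\begin{theorem}
\label{main1}
We have $0<T<\infty$ and
\begin{equation}
\label{law}
\lim_{|Q|\to\infty}\frac{I(Q)}{|Q|^{3/4}}=T.
\end{equation}
Moreover there is $K\geq1$ such that every integer is at distance at most $K$
from $\cS$, and
\begin{equation}
\label{binding}
I(Q+Q')<I(Q)+I(Q')\qquad\text{whenever $|Q|,|Q'|\geq K$}.
\end{equation}
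\end{theorem}

Thus the sharp growth law is settled, and Faddeev knots exist for a positive
proportion of all charges. We do not prove that $\cS=\Z$, see
Remark~\ref{gap}.

\subsection{Main result in the case of infinite charge}

Problem \eqref{P} also describes a large knot on the length scale $Q^{1/4}$.

\begin{theorem}
\label{main2}
Problem \eqref{P} has a solution. If $u_n\in X$, $Q_n=Q(u_n)\to+\infty$ and
$E(u_n)/I(Q_n)\to1$, then, along a subsequence and for suitable $x_n\in\R^3$,
the fields $B_{u_n}(x_n+Q_n^{1/4}\,\cdot)$ converge weakly in $L^2$ to a solution
of \eqref{P}.
\end{theorem}

Our starting point is the treatment of nonsmooth constrained problems by
Jeanjean and Squassina \cite{JS}, which goes back to Brezis and Lieb \cite{BL}.
To minimize $J$ under a constraint $V=1$, they obtain from dilations an inequality
$J\geq TV^\theta$ with $\theta<1$. They test it on compactly supported
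perturbations of a minimizing sequence, and deduce that a nontrivial weak limit
carries the whole constraint. For \eqref{faddeev} both tools seem to be lost,
because the charge is unchanged by dilations and by small perturbations. We
recover the dilations by letting them act on local averages of $B_u$, while the
microstructure keeps its size. As perturbation we insert a thin flux ring. Its
cost is proportional to its length, but it changes the charge by an amount
proportional to the enclosed area.

Some further ideas are borrowed. The relation between helicity and linking of flux
tubes is due to Moffatt \cite{M}, and Arnold \cite{A} interpreted helicity as an
asymptotic Hopf invariant. The passage from many flux lines to a continuous field
is familiar in Ginzburg--Landau theory \cite{BJOS}. Controlled extension over the
skeleta of a grid is a standard device of quantitative topology \cite{G}.

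\section{The case of finite charge}

\subsection{Conditions $\boldsymbol{(C1)}$-$\boldsymbol{(C3)}$}

The letters $c,C$ denote positive constants, which are absolute unless otherwise
stated. The substitution $x\mapsto-x$ shows that $I(-Q)=I(Q)$. We take the
following from \cite{LY}, see also \cite{LY2,HLY}.

\begin{proposition}
\label{LY}
For $u\in X$ one has $B_u\in Y$ and $Q(u)\in\Z$, and \eqref{growth} holds. For
every integer $Q\neq0$ there are finitely many $Q_i\in\cS\setminus\{0\}$ with
\begin{equation}
\label{split}
Q=\sum_iQ_i,\qquad \sum_iI(Q_i)\leq I(Q).
\end{equation}
\end{proposition}

We shall reduce Theorem \ref{main1} to three conditions.
\vskip6pt\noindent
$\boldsymbol{(C1)}$ For all integers $Q\geq1$ and $|a|\leq Q/2$,
$$
|I(Q+a)-I(Q)|\leq C\big(|a|^{1/2}+|a|Q^{-1/4}\big).
$$
\noindent
$\boldsymbol{(C2)}$ $0<T<\infty$ and $\liminf_{Q\to+\infty}I(Q)/Q^{3/4}\geq T$.
\vskip8pt\noindent
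$\boldsymbol{(C3)}$ $\limsup_{Q\to+\infty}I(Q)/Q^{3/4}\leq T$.
\vskip4pt

\begin{proposition}
\label{abstract}
Conditions {\bf (C1)-(C3)} imply the conclusions of Theorem~\ref{main1}.
\end{proposition}
\begin{proof}
Formula \eqref{law} is immediate. Let $Q\to+\infty$ and consider \eqref{split},
with $Q_1=\max_iQ_i$. We first show that $Q_1/Q\to1$. Given a small $\eps>0$,
choose $N$ such that $|I(q)/|q|^{3/4}-T|\leq\eps$ for $|q|\geq N$. By
\eqref{growth} we have $\sum|Q_i|^{3/4}\leq CQ^{3/4}$, so the terms with $|Q_i|<N$
add up to $O(N^{1/4}Q^{3/4})$. For the other terms the numbers $x_i=Q_i/Q$ satisfy
$$
\sum|x_i|^{3/4}\leq\frac{T+\eps}{T-\eps},\qquad
1-o(1)=\sum x_i\leq x_1^{1/4}\,\frac{T+\eps}{T-\eps}.
$$
Since $\eps$ is arbitrary, $x_1\to1$. Thus $a=Q-Q_1$ is $o(Q)$, and {\bf (C1)}
gives
$$
c|a|^{3/4}\leq c\sum_{i\geq2}|Q_i|^{3/4}\leq I(Q)-I(Q_1)
\leq C|a|^{1/2}+o(1)|a|^{3/4}.
$$
Hence $a$ stays bounded. As $Q_1\in\cS$, $0\in\cS$ and $\cS=-\cS$, the distance
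to $\cS$ is bounded on $\Z$.

For \eqref{binding} we may assume $K\leq|Q'|\leq Q$. If $|Q'|\leq\eps Q$, then
$$
I(Q+Q')-I(Q)\leq C(K^{-1/4}+\eps^{1/4})|Q'|^{3/4}<I(Q'),
$$
provided $\eps$ is fixed small and $K$ is large. If $|Q'|>\eps Q$, then
$Q^{3/4}+|Q'|^{3/4}-|Q+Q'|^{3/4}\geq c_\eps Q^{3/4}$ with $c_\eps>0$. By
\eqref{law}, each term $I(q)$ in \eqref{binding} equals $T|q|^{3/4}+o(Q^{3/4})$,
uniformly in $Q'$. So \eqref{binding} holds for $K$ large.
\end{proof}

\subsection{Some facts on helicity and on sphere-valued maps}

Let $H(B,B')=(16\pi^2)^{-1}\int A[B]\cdot B'$. This is a symmetric bilinear form
on $Y$, continuous for the norm of $L^1\cap L^2$. Indeed $\curl A[B]=B$ and
$\|A[B]\|_6\leq C\|DA[B]\|_2=C\|B\|_2$, and H\"older's inequality gives
\begin{equation}
\label{hel1}
|H(B,B')|\leq C\|B\|_2\|B'\|_{6/5},\qquad
|H(B)|\leq C\Big(\int_{\R^3}|B|+|B|^2\Big)^{4/3}.
\end{equation}
If $\eta\in L^2$ has compact support and $\curl\eta\in L^2$, then
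\begin{equation}
\label{hel2}
16\pi^2H(B,\curl\eta)=\int_{\R^3}B\cdot\eta.
\end{equation}
Suppose that each component of $b$ is the convolution of the same component of
$B'$ with a probability measure carried by $\{|x|\leq R\}$. Moving the
convolutions onto $A[B]$, we get
\begin{equation}
\label{hel3}
\Big|\int_{\R^3}A[B]\cdot(b-B')\Big|\leq CR\|B\|_2\|B'\|_2.
\end{equation}
If $(B_n)$ is bounded in $Y$ and $B_n\rightharpoonup B$ in $L^2$, then $B\in Y$
and $A[B_n]\to A[B]$ in $L^2_{\rm loc}$, by Rellich's theorem.

Fix a smooth $\chi:\R^3\to[0,1]$ with $\chi=1$ for $|x|\leq1$ and $\chi=0$ for
$|x|\geq2$, and put $\chi_r=\chi(\cdot/r)$.

\begin{lemma}
\label{cutoff}
If $B\in Y$, then $|D\chi_r|\,|A[B]|\to0$ in $L^1\cap L^2$ as $r\to\infty$.
\end{lemma}
\begin{proof}
The $L^2$ norm is at most $C\|A[B]\|_{L^6(\{|x|>r\})}$. Testing $\dvg B=0$ with
$x_k\chi_r$ shows that $\int B=0$. Hence
$A[B](x)=\int(k(x-y)-k(x))\times B(y)\,dy$, where $k(x)=-x/(4\pi|x|^3)$. So the
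$L^1$ norm is at most $C\int\omega(y/r)|B(y)|\,dy$, where
$\omega(y)=\int_{1<|x|<2}|k(x-y)-k(x)|\,dx$. This function is bounded and tends to
$0$ as $y\to0$, and dominated convergence applies.
\end{proof}

Smooth maps are dense among $H^1$ maps from a closed surface to $S^2$ \cite{SU}.
Therefore $(4\pi)^{-1}\int J_v$ is an integer, the degree, when $v$ is an $H^1$
map on a two-dimensional torus, or on a square with constant boundary values. We
also need the following extension property.
\vskip5pt\noindent
{\bf (L)} If $1\leq k\leq n$, an $M$-Lipschitz map from the boundary of the unit
$k$-cube to $S^n$ has a $C(M,n)$-Lipschitz extension to the cube.
\vskip5pt\noindent
For a single map this follows from $\pi_{k-1}(S^n)=0$. The constant is uniform by
Ascoli's theorem, since two uniformly close maps are joined by the normalized
linear homotopy.

\begin{lemma}
\label{curves}
Let $\ell\geq1$ and $\gamma\in H^1(\R/\ell\Z;S^2)$.
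\begin{itemize}
\item[(i)] There is a homotopy $h(s,t)$, $0\leq t\leq1$, of closed curves in $S^2$
from $\gamma$ to $p$, of class $H^1$, with $|\partial_th|\leq C$ and
$|\partial_sh|\leq C(1+|\gamma'|)$.
\item[(ii)] There is $O\in H^1(\R/\ell\Z;SO(3))$ with $Op=\gamma$ and
$|O'|\leq C(1+|\gamma'|)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Use the parameter $\tau(s)=\kappa\int_0^s(1+|\gamma'|)$, where
$\kappa\in[1,2]$ makes $\tau(\ell)$ an integer. In this parameter the curve is
$1$-Lipschitz. Join its points with $\tau\in\Z$ to $p$ by shortest geodesics, and
fill the resulting unit squares by {\bf (L)}.

(ii) Transport a frame parallel along $\gamma$. The holonomy is a rotation by an
angle less than $2\pi$, which we undo at constant speed.
\end{proof}

\begin{lemma}
\label{propW}
The function $W$ is even and convex, and
\begin{equation}
\label{boundW}
2|\beta|+\beta^2\leq W(\beta)\leq C(|\beta|+\beta^2),\qquad
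\lim_{\beta\to0}\frac{W(\beta)}{|\beta|}=2.
\end{equation}
In particular,
\begin{equation}
\label{lipW}
|W(\beta)-W(\beta')|\leq C(1+|\beta|+|\beta'|)|\beta-\beta'|.
\end{equation}
\end{lemma}
\begin{proof}
A reflection shows that $W$ is even, and $W(0)=0$. The lower bound follows from
$|Dv|^2\geq2|J_v|$ and Jensen's inequality. Truncating a concentrated inverse
stereographic projection, we find a smooth map in $\cV(1,1)$ with Dirichlet
integral at most $4\pi(2+\eps)$. Its dilations give
$W(\beta)\leq(2+\eps)|\beta|+C_\eps\beta^2$, and \eqref{boundW} follows.

Let $v_i\in\cV(L_i,d_i)$ with $4\pi d_i=\beta_iL_i^2$, for $i=1,2$, and let
$\beta=t\beta_1+(1-t)\beta_2$ with $0<t<1$. Take $L\to\infty$ with
$\beta L^2\in4\pi\Z$. Cut $(0,L)^2$ into three strips, with area fractions
$(1-\eps)t$, $(1-\eps)(1-t)$ and $\eps$. Tile the first two, up to an area $O(L)$,
with translates of $v_1$ and $v_2$. The degree still missing from $\beta L^2/4\pi$
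is $\eps\beta L^2/4\pi+O(L)$. Distribute it among the unit squares of the third
strip, using degrees bounded by $|\beta|+2$, and use the value $p$ elsewhere. In
the limit,
$$
W(\beta)\leq\frac t{L_1^2}\int e(v_1)+\frac{1-t}{L_2^2}\int e(v_2)+C_\beta\eps,
$$
which proves convexity.
\end{proof}

By \eqref{hel1} and \eqref{boundW} we have $T>0$. Replacing $B$ by
$B(\cdot/\lambda)$ multiplies $\cW$ by $\lambda^3$ and $H$ by $\lambda^4$, while
$B(-\,\cdot)$ has the opposite helicity. Hence $T<\infty$ and
\begin{equation}
\label{scaling}
\cW(B)\geq T|H(B)|^{3/4}\qquad\text{for all $B\in Y$}.
\end{equation}
This is our counterpart of the scaling inequality of \cite{BL,JS}.

The maps in \eqref{defW} may be discontinuous. The next lemma is a sufficient
substitute for their approximation in energy by smooth maps.

\begin{lemma}
\label{regul}
Regard $v\in\cV(L,d)$ as a map on the torus $\R^2/L\Z^2$. On this torus there are
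an $H^1$ map $\tilde v$ and a smooth map $\varphi$, both into $S^2$ and of degree
$d$, such that $e(\tilde v)\leq e(v)$ and $|\tilde v-\varphi|\leq1/2$ a.e.
\end{lemma}
\begin{proof}
Let $z_j$ be the points of a square grid on the torus with small mesh $h$. Choose
$\eps_h>0$, with $\eps_h\to0$ as $h\to0$, so that $\int|Dv|^2\leq\eps_h^2$ on every
disc of radius $8h$. By Poincar\'e's inequality and Fubini's theorem, there is a
disc $D_j$ with centre $z_j$ and radius in $(h,2h)$ on whose boundary $v$ is within
$C\eps_h$ of its mean over $\{|z-z_j|<2h\}$. The means at neighbouring grid points
differ by at most $C\eps_h$. So there are $q_j\in S^2$ and $\theta=C\eps_h$ such
that $\dist(v,q_j)\leq\theta$ on $\partial D_i$ whenever $|z_i-z_j|\leq6h$.

In polar coordinates about $q_j$, let $\Pi_j:S^2\to S^2$ replace the polar angle
$\vartheta$ by $\max\{0,\min\{\vartheta,2\theta-\vartheta\}\}$. This is a
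$1$-Lipschitz retraction onto the cap of radius $\theta$. The sets
$\Omega_j=D_j\setminus\bigcup_{i<j}D_i$ partition the torus, and we put
$\tilde v=\Pi_j\circ v$ on $\Omega_j$. The traces on the circles bounding
$\Omega_j$ are unchanged, so $\tilde v\in H^1$. Moreover
$D\tilde v^TD\tilde v\leq Dv^TDv$, whence $e(\tilde v)\leq e(v)$. The modification
on one $\Omega_j$ changes the degree by an integer of size at most $\eps_h^2$, that
is, not at all.

Finally, $\tilde v$ oscillates by at most $C\theta$ on discs of radius $h$. For $h$
small we take as $\varphi$ its normalized mollification at scale $h$. The
normalized linear homotopy shows that $\varphi$ has degree $d$.
\end{proof}

\subsection{Verification of conditions $\boldsymbol{(C1)}$-$\boldsymbol{(C3)}$}

We begin with two ways of changing the charge.

\begin{lemma}
\label{unit}
For all $Q\in\Z$ we have $I(Q\pm1)\leq I(Q)+C$.
\end{lemma}
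\begin{proof}
Let $u\in X$ have charge $Q$. By Sobolev's inequality, after a rotation of the
target, $u-p\in L^6$. Fix a smooth $g:\R^3\to SO(3)$, equal to the identity outside
the unit ball, such that $Q(gp)=\pm1$. It is obtained from a map of degree $\pm1$
into $SU(2)$. Put $u_y=u(\cdot+y)$ and let $|y|\to\infty$. On the unit ball,
$u_y\to p$ in $H^1$ and $B_{u_y}\to0$ in $L^2$, and there
$$
|D(gu_y)-D(gp)|+|B_{gu_y}-B_{gp}|\leq C\big(|u_y-p|+|Du_y|+|B_{u_y}|\big).
$$
Hence $E(gu_y)\to E(u)+E(gp)$ and $B_{gu_y}-B_{u_y}-B_{gp}\to0$ in $Y$. Also
$H(B_{u_y},B_{gp})\to0$. So the integer $Q(gu_y)$ equals $Q\pm1$ for $|y|$ large.
\end{proof}

We now describe the insertion of a ring. Fix $k\in\{1,2,3\}$ and write
$z=(z',z_k)$ for $z\in\R^3$. For $x\in\R^3$ and $\rho\geq4$ let
$$
\Gamma=\Gamma_k(x,\rho)=x+\{z:\,|z'|=\rho,\ z_k=0\},\qquad
N_\Gamma=\{\dist(\cdot,\Gamma)<1\}.
$$
As coordinates of $x+z\in N_\Gamma$ we use the arclength $s$ of its projection on
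$\Gamma$ and $y=(|z'|-\rho,z_k)$. They distort lengths by a bounded factor. For a
Borel function $f\geq0$ put
$$
m_\Gamma(f)=\int_\Gamma f\,ds+\int_{N_\Gamma}\frac f{\dist(\cdot,\Gamma)}.
$$
By Fubini's theorem,
\begin{equation}
\label{fubini}
\int_{\R^3}m_{\Gamma_k(x,\rho)}(f)\,dx\leq C\rho\int_{\R^3}f.
\end{equation}
Given $u\in X$, fix Borel representatives, and choose mollifications $u_n$ of $u$
and $B_n$ of $B_u$ such that the functions
$f_n=|u_n-u|^2+|Du_n-Du|^2+|B_n-B_u|^2$ satisfy $\sum_n\int f_n<\infty$. We call
$\Gamma$ {\em regular} if $m_\Gamma(e(u))<\infty$ and $m_\Gamma(f_n)\to0$. By
\eqref{fubini}, $\Gamma_k(x,\rho)$ is regular for almost every $(x,\rho)$.

Fix once and for all a smooth $\psi:\R^2\to S^2$, with $\psi=p$ for $|y|\geq1/2$,
such that $j=J_\psi/4\pi$ is a radial probability density. Set
\begin{equation}
\label{defPhi}
\vartheta_\rho(z)=\int_{|z'|-\rho}^\infty j(y_1,z_k)\,dy_1,\qquad
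\Phi_k(x,\rho)=\int_{\R^3}\vartheta_\rho(z)B_u^k(x+z)\,dz.
\end{equation}
Thus $\Phi_k$ is the average, with weight $j(y)$, of the flux of $B_u$ through the
discs bounded by the circles $\{y={\rm const}\}$.

\begin{lemma}
\label{ring}
Let $u\in X$, let $\Gamma=\Gamma_k(x,\rho)$ be regular and put
$M=\rho+m_\Gamma(e(u))$. For either choice of the sign there is $\hat u\in X$ with
$$
E(\hat u)\leq E(u)+CM,\qquad
\Big|Q(\hat u)-Q(u)\pm\frac{\Phi_k(x,\rho)}{2\pi}\Big|\leq CM^{4/3}.
$$
\end{lemma}
\begin{proof}
Let $\Psi(s,y)=(s,(2|y|-1)_+\,y/|y|)$ on $N_\Gamma$, and let $\Psi$ be the identity
elsewhere. This map is $C$-Lipschitz and collapses $\{|y|\leq1/2\}$ onto $\Gamma$.
On $\{1/2<|y|<1\}$ it is injective, with Jacobian comparable to
$\dist(\Psi,\Gamma)$. Thus $\int_{N_\Gamma}f\circ\Psi\leq Cm_\Gamma(f)$. Since
$\Gamma$ is regular, $\gamma=u|_\Gamma$ belongs to $H^1$ and
$u_n\circ\Psi\to u\circ\Psi$ in $H^1_{\rm loc}$. The chain rule holds for
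$u\circ\Psi$, and its energy in $N_\Gamma$ is at most $CM$.

With $O$ from Lemma \ref{curves}(ii), define
$$
\hat u=O(s)\psi(y)\quad\text{for $|y|\leq1/2$},\qquad
\hat u=u\circ\Psi\quad\text{elsewhere}.
$$
Both formulas give $\gamma(s)$ on $\{|y|=1/2\}$. In the inner tube the
$y$-derivatives are bounded, so $e(\hat u)\leq C(1+|\gamma'|^2)$ there. Hence
$\int_{N_\Gamma}e(\hat u)\leq CM$, which is the energy bound.

To compute the charge we identify vector fields with forms. For a smooth closed
$2$-form $F$, the homotopy formula gives $\Psi^*F-F=d\eta_1$, where $\eta_1$ is
obtained by integrating the contraction of $F$ along the radial segment from a
point to its image under $\Psi$. So $\eta_1=0$ outside $N_\Gamma$, and
$$
|\eta_1(s,y)|\leq C\int_0^1\Big|F\Big(s,\frac{ry}{|y|}\Big)\Big|\,dr,\qquad
\|\eta_1\|_2^2\leq Cm_\Gamma(|F|^2).
$$
By regularity of $\Gamma$ these facts pass from $F=B_n$ to $F=B_u$. In the inner
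tube $\Psi^*F=0$. Write $O^{-1}O'w=\xi(s)\times w$ for $w\in\R^3$. Since
$\psi\cdot((\xi\times\psi)\times\partial_i\psi)=\xi\cdot\partial_i\psi$, the
pull-back of the area form by $O\psi$ is $G+d\eta_2$, where
$$
G=4\pi j(y)\,dy_1\wedge dy_2,\qquad \eta_2=-\xi(s)\cdot(\psi(y)-p)\,ds.
$$
Both forms extend by zero. With $\eta=\eta_1+\eta_2$ we obtain
$$
B_{\hat u}-B_u=G+\curl\eta,\qquad \|\eta\|_2^2\leq CM.
$$
By Stokes' theorem, $\int A[B_u]\cdot G=\pm4\pi\Phi_k(x,\rho)$, with a sign which
depends only on orientations. It is reversed by using $\psi(y_1,-y_2)$ instead of
$\psi$. Therefore, by \eqref{hel2},
$$
Q(\hat u)-Q(u)=\pm\frac{\Phi_k(x,\rho)}{2\pi}
+\frac1{8\pi^2}\int_{N_\Gamma}B_u\cdot\eta+H(B_{\hat u}-B_u).
$$
The second term is $O(M)$, and the third is $O(M^{4/3})$ by \eqref{hel1}.
\end{proof}

The next lemma finds, in a map of large charge, a short ring enclosing
approximately a prescribed flux.

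\begin{lemma}
\label{step}
There are $a_0\geq1$ and $\delta\in(0,1/4)$ with the following property. If
$Q\geq1$ and $a$ are integers with $a_0\leq|a|\leq\delta Q^{1/2}$, then
$I(Q+a')\leq I(Q)+C|a|^{1/2}$ for some integer $a'$ with $|a'-a|\leq|a|/2$.
\end{lemma}
\begin{proof}
Put $\lambda=Q^{1/4}$ and take $u$ of charge $Q$ with
$E(u)\leq I(Q)+1\leq C\lambda^3$. Let $\kappa\in(0,1)$ be an absolute constant,
chosen below, and define $R$ by $\kappa R^2=2\pi|a|$. We take $a_0$ so large that
$R\geq8$. Write $m_k(x,\rho)=m_{\Gamma_k(x,\rho)}(e(u))$ and set
\begin{gather*}
b_k(x)=\Phi_k(x,R)\Big/\int_{\R^3}\vartheta_R,\\
t_k(x)=\frac1{R^2}\Big(\int_{\R^3}\vartheta_R(z)\,e(u)(x+z)\,dz
+\int_4^Rm_k(x,\rho)\,d\rho\Big).
\end{gather*}
Since $\pi R^2\leq\int\vartheta_R\leq CR^2$, Jensen's inequality and \eqref{fubini}
give
\begin{equation}
\label{bt}
|b_k|\leq\min\{t_k,t_k^{1/2}\},\qquad \int_{\R^3}t_k\leq C\lambda^3.
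\end{equation}

We claim that, for some $k$, $|b_k|\geq\kappa(1+t_k)$ on a set of positive measure.
Suppose not. Where $t_k\leq1$ we then have $|b_k|^{6/5}\leq(2\kappa)^{1/5}t_k$,
and where $t_k>1$ we have $|b_k|^{6/5}\leq(2\kappa t_k)^{4/5}t_k^{1/5}$. So
$b=(b_1,b_2,b_3)$ satisfies $\|b\|_{6/5}\leq C\kappa^{1/6}\lambda^{5/2}$. By
\eqref{hel3} and $\|A[B_u]\|_6\leq C\lambda^{3/2}$,
$$
16\pi^2\lambda^4=\int_{\R^3}A[B_u]\cdot B_u
\leq C\kappa^{1/6}\lambda^4+CR\lambda^3
\leq C\big(\kappa^{1/6}+(\delta/\kappa)^{1/2}\big)\lambda^4.
$$
This is false if first $\kappa$ and then $\delta$ are fixed small enough, and the
claim follows.

Choose $x$ in this set such that $t_k(x)<\infty$ and $\Gamma_k(x,\rho)$ is regular
for a.e.\ $\rho$. We omit $x$ and $k$ from the notation. By \eqref{bt} we have
$t\leq\kappa^{-2}$. Since $\vartheta_4\leq\vartheta_R$, it follows that
$$
|\Phi(R)|\geq\kappa R^2=2\pi|a|,\qquad |\Phi(4)|\leq CR,\qquad
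\int_4^Rm(\rho)\,d\rho\leq CR^2.
$$
By \eqref{defPhi}, $|\Phi'(\rho)|\leq C\int_{N_\Gamma}|B_u|\leq C(Rm(\rho))^{1/2}$.
Thus
$$
|\Phi(\rho)-\Phi(\rho')|\leq CR^{3/2}|\rho-\rho'|^{1/2}\qquad\text{on $[4,R]$}.
$$
If $a_0$ is large, there is $\rho_0\in[4,R]$ with $|\Phi(\rho_0)|=2\pi|a|$. For
$\eps\in(0,1/2)$, take a subinterval of $[4,R]$ of length $\eps R$ containing
$\rho_0$. It contains a regular radius $\rho$ with $m(\rho)\leq CR/\eps$. With the
appropriate sign, Lemma \ref{ring} gives
$$
E(\hat u)\leq E(u)+CR/\eps,\qquad
|Q(\hat u)-Q-a|\leq C\eps^{1/2}R^2+C(R/\eps)^{4/3}.
$$
The last bound is at most $|a|/2$ if first $\eps$ is fixed small and then $a_0$ is
large. We take $a'=Q(\hat u)-Q$.
\end{proof}

\begin{lemma}
\label{lemma1}
Condition $\boldsymbol{(C1)}$ is satisfied.
\end{lemma}
\begin{proof}
Let first $1\leq|a|\leq\delta Q^{1/2}$. Starting from $Q$, apply Lemma \ref{step}
repeatedly, aiming each time at $Q+a$. After $n\geq1$ steps the remaining difference
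is at most $2^{-n}|a|$ and the current charge is at least $Q/2$. So the lemma
applies until the difference is less than $a_0$, and then we use Lemma \ref{unit}.
Summing a geometric series,
\begin{equation}
\label{sqrt}
I(Q+a)\leq I(Q)+C|a|^{1/2}.
\end{equation}
By Lemma \ref{unit}, this holds also for $|a|=1$ and every $Q$.

Now let $|a|\leq Q/2$. Join $Q$ and $Q+a$, in either direction, by steps of length
$\max\{1,\lfloor\delta(Q/2)^{1/2}\rfloor\}$ and at most one shorter step. There are
at most $C|a|Q^{-1/2}$ full steps, and by \eqref{sqrt} each costs at most
$CQ^{1/4}$. The shorter one costs at most $C|a|^{1/2}$.
\end{proof}

\begin{lemma}
\label{lemma2}
For every $\eps\in(0,1)$ there is $R>0$ such that, for all $u\in X$, the average
$b(x)$ of $B_u$ over $\{|z-x|<R\}$ satisfies
\begin{equation}
\label{average}
\cW(b)\leq(1+\eps)^2E(u),\qquad |H(b)-Q(u)|\leq CR\,E(u).
\end{equation}
Consequently, condition $\boldsymbol{(C2)}$ is satisfied.
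\end{lemma}
\begin{proof}
The second estimate follows from \eqref{hel3}, because
$H(b)-H(B_u)=H(b+B_u,b-B_u)$.

For the first, let $\nu$ be a unit vector and let $S_0$ be a square of side
$L\geq1$, centred at $0$ and normal to $\nu$. For a.e.\ $z$, the restriction $v$ of
$u$ to $S=z+S_0$ is in $H^1$ and has a trace $\gamma\in H^1(\partial S)$. Moreover
$J_v=B_u\cdot\nu$, $e(v)\leq e(u)$ and $|\gamma'|^2\leq e(u)$. Let $\beta$ and
$\sigma$ be the means of $B_u\cdot\nu$ and $e(u)$ over $S$, and let $\sigma'$ be the
mean of $e(u)$ over $\partial S$.

Extend $v$ over a collar of width one by Lemma \ref{curves}(i). In the collar the
energy is at most $CL(1+\sigma')$, and the integral of $|J_v|$ is at most
$CL(1+\sigma')^{1/2}$. The extension belongs to $\cV(L+2,d)$ for some $d$. So
$\beta'=4\pi d/(L+2)^2$ satisfies
$$
W(\beta')\leq\sigma+\frac CL(1+\sigma'),\qquad
|\beta-\beta'|\leq\frac CL(1+\sigma+\sigma')^{1/2}.
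$$
Since $\beta^2\leq\sigma$, \eqref{lipW} yields
\begin{equation}
\label{square}
W(\beta)\leq\sigma+\frac CL(1+\sigma+\sigma').
\end{equation}

Take $R=L^2$ and put
$$
\bar e(x)=\frac3{4\pi R^3}\int_{\{|z-x|<R+L\}}e(u),\qquad\text{so that}\quad
\int_{\R^3}\bar e=\Big(1+\frac1L\Big)^3E(u).
$$
Given $x$, choose $\nu$ with $b(x)\cdot\nu=|b(x)|$, and average \eqref{square} over
$\{|z-x|<R\}$. The means of $\sigma$ and $\sigma'$ are at most $\bar e(x)$.
Translating this ball by at most $L$ changes it by a fraction $O(1/L)$ of its volume.
So, by the Cauchy--Schwarz inequality, the mean of $\beta$ differs from $|b(x)|$ by
at most $C(\bar e(x)/L)^{1/2}$. Jensen's inequality and \eqref{lipW} give
$$
W(|b|)\leq\bar e+CL^{-1/2}(1+\bar e).
$$
We also have $2|b|\leq\bar e$. Hence, by the limit in \eqref{boundW}, there is
$\tau>0$ depending only on $\eps$ such that $W(|b|)\leq(1+\eps)\bar e$ wherever
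$\bar e\leq\tau$. Where $\bar e>\tau$, the same inequality follows from the last
display if $L$ is large. Integration proves \eqref{average}.

Finally, take $u$ of charge $Q$ with $E(u)\leq I(Q)+1$. By \eqref{scaling},
\eqref{average} and \eqref{growth}, for $Q$ large,
$$
(1+\eps)^2(I(Q)+1)\geq T\big(Q-CRQ^{3/4}\big)^{3/4}.
$$
We let $Q\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{lemma}
\label{lemma3}
Condition $\boldsymbol{(C3)}$ is satisfied.
\end{lemma}
\begin{proof}
Let $\eps>0$. By Lemma \ref{cutoff}, every $B\in Y$ is the limit in $Y$ of
$\curl(\chi_rA[B])$. We mollify this potential and then interpolate it affinely on
a fine regular triangulation. Both $\cW$ and $H$ are continuous on $Y$. After a
dilation, we thus find a continuous, compactly supported, piecewise affine field $A$
such that $b=\curl A$ satisfies
$$
H(b)=1,\qquad \cW(b)\leq T+\eps.
$$
Let $P_1,\dots,P_N$ be closed simplices of the triangulation covering the support of
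$A$, and let $P_0$ be the closure of the remaining set. Write $b=b_j$ on $P_j$. In
the rest of the proof constants may depend on all the choices made, but not on the
large parameter $\lambda$. We put $A_\lambda(x)=\lambda A(x/\lambda)$, so that
$|DA_\lambda|\leq C$.

If $b_j\neq0$, take a nearly optimal map in the definition of $W(|b_j|)$ and apply
Lemma \ref{regul}. Regard the two resulting maps as periodic maps on the plane
$b_j^\perp$, oriented by $b_j$, and extend them to be constant along $b_j$. This
gives periodic maps $v_j,\varphi_j:\R^3\to S^2$, with $\varphi_j$ smooth and
$|v_j-\varphi_j|\leq1/2$. Both $B_{v_j}$ and $B_{\varphi_j}$ have mean $b_j$. If
$b_j=0$, in particular if $j=0$, put $v_j=\varphi_j=p$. We can arrange that
\begin{equation}
\label{cells}
\sum_{j=1}^N|P_j|\,\langle e(v_j)\rangle\leq T+2\eps,
\end{equation}
where the brackets denote the mean over a period.

To glue the $\varphi_j$ we lift them to $S^3\subset{\mathbb C}^2$. Let
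${\mathfrak h}:S^3\to S^2$ be the Hopf map, oriented so that
$B_{{\mathfrak h}\circ Z}=2\curl{\rm Im}(\bar Z\cdot DZ)$. We have
$B_{\varphi_j}=b_j+\curl\alpha_j$ with $\alpha_j$ smooth and periodic. For $j\geq1$
the set $\lambda P_j$ is convex. So $\varphi_j$ has there a smooth lift $Z_j$, and
after multiplying it by a phase we have
$2\,{\rm Im}(\bar Z_j\cdot DZ_j)=A_\lambda+\alpha_j$. Then
\begin{equation}
\label{covariant}
\Big|DZ_j-\frac{\rm i}2Z_j\otimes A_\lambda\Big|^2
=\frac14\big(|D\varphi_j|^2+|\alpha_j|^2\big)\leq C\qquad\text{on $\lambda P_j$}.
\end{equation}
On $\lambda P_0$, where $A_\lambda=0$, we take a constant lift $Z_0$.

Let $K_j$ be the union of the closed cubes of the unit lattice contained in the
interior of $\lambda P_j$, and set $Z=Z_j$ on $K_j$. Choose a vertex $x_\sigma$ of
each cell $\sigma$ of the lattice. We extend $Z$ continuously to $\R^3$ in such a way
that
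\begin{equation}
\label{gauge}
x\longmapsto\exp\Big(-\frac{\rm i}2A_\lambda(x_\sigma)\cdot x\Big)Z(x)
\quad\text{is $C$-Lipschitz on every cell $\sigma$}.
\end{equation}
For the cells of $K_j$ this follows from \eqref{covariant}. On the other vertices
define $Z$ arbitrarily, and proceed by induction on the dimension. If $\sigma'$ is a
face of $\sigma$, then $|A_\lambda(x_\sigma)-A_\lambda(x_{\sigma'})|\leq C$. So the
map in \eqref{gauge} is $C$-Lipschitz on $\partial\sigma$, and it extends to $\sigma$
by {\bf (L)} with $n=3$. Since ${\mathfrak h}$ is invariant under phases,
$w={\mathfrak h}\circ Z$ is $C$-Lipschitz on $\R^3$. It equals $\varphi_j$ on $K_j$.

Let $\zeta_j=\min\{1,\dist(\cdot,\R^3\setminus K_j)\}$ and define
$$
u_\lambda=\frac{w+\sum_j\zeta_j(v_j-\varphi_j)}{|w+\sum_j\zeta_j(v_j-\varphi_j)|}.
$$
The denominator is at least $1/2$. On $K_j$ the derivative of the numerator is
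$\zeta_jDv_j$ plus a bounded matrix, so its minors of order two are bounded by
$C(1+|Dv_j|+|B_{v_j}|)$. Hence $e(u_\lambda)\leq C(1+e(v_j))$ on $\lambda P_j$.
Moreover $u_\lambda=v_j$ on $\lambda P_j$, except within a bounded distance of the
boundary. The exceptional set is covered by $O(\lambda^2)$ unit cubes. By
periodicity and \eqref{cells},
$$
E(u_\lambda)\leq(T+2\eps)\lambda^3+O(\lambda^2),\qquad
B_{u_\lambda}(\lambda\,\cdot)\rightharpoonup b\quad\text{in $L^2$}.
$$
The rescaled fields are supported in a fixed ball, so their helicities tend to
$H(b)$. That is, $Q(u_\lambda)=(1+o(1))\lambda^4$. Taking $\lambda=Q^{1/4}$ and using
{\bf (C1)}, we conclude that
$$
I(Q)\leq I(Q(u_\lambda))+o(Q^{3/4})\leq(T+2\eps+o(1))Q^{3/4}.
$$
Since $\eps$ is arbitrary, the proof is complete.
\end{proof}
\smallskip

\noindent{\bf Proof of Theorem \ref{main1}.} Lemmas \ref{lemma1}, \ref{lemma2} and
\ref{lemma3} supply the hypotheses of Proposition \ref{abstract}. \hfill $\Box$

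\begin{remark}
\label{gap}
The proof shows that in \eqref{split} all the pieces except one carry a bounded total
energy. It does not exclude such small pieces, because for bounded $a$ we cannot
compare the cost $C|a|^{1/2}$ of a ring with $I(a)$. The equality $\cS=\Z$ therefore
remains open. If one knew that $I(Q+1)-I(Q)\to0$, the proof of
Proposition~\ref{abstract} would give $Q\in\cS$ for all large $|Q|$. We have no
numerical value for $K$.
\end{remark}

\section{The case of infinite charge}

For problem \eqref{P} the inequality \eqref{scaling} is exact, and no part of the
constraint can be lost. Consider the condition
\vskip6pt\noindent
$\boldsymbol{(D)}$ If $b_n\in Y$, $H(b_n)\to1$ and $\limsup_n\cW(b_n)\leq T$, then a
subsequence of suitable translates of $b_n$ converges weakly in $L^2$ to a solution of
\eqref{P}.
\vskip4pt

\begin{proposition}
\label{compact}
Condition $\boldsymbol{(D)}$ is satisfied.
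\end{proposition}
\begin{proof}
By \eqref{boundW}, $(b_n)$ is bounded in $Y$. Put $A_n=A[b_n]$. Since $\|b_n\|_1$ is
bounded, for a small $\tau>0$ and all large $n$ we have
$$
1\leq\int_{\{|A_n|>\tau\}}|A_n||b_n|
\leq\|A_n\|_6\|b_n\|_2\,\big|\{|A_n|>\tau\}\big|^{1/3}.
$$
Lieb's lemma \cite[Lemma 6]{L} states that a bounded sequence in $H^1(\R^3)$, which
exceeds a fixed positive level on sets of measure bounded below, has translates with a
nonzero weak limit along a subsequence. We apply it to $(|A_n|-\tau/2)_+$. After
translations and extraction, $b_n\rightharpoonup B$ in $L^2$ and $A_n\to A=A[B]$ in
$L^2_{\rm loc}$, with $A\neq0$. Thus $B\neq0$.

Let $h=H(B)$ and
$$
b_n^r=b_n-\curl(\chi_rA_n)=(1-\chi_r)b_n-D\chi_r\times A_n.
$$
By \eqref{hel2},
$$
H(b_n^r)=H(b_n)-\frac1{16\pi^2}\int_{\R^3}(2\chi_r-\chi_r^2)A_n\cdot b_n.
$$
This tends to $1-h$ when first $n\to\infty$ and then $r\to\infty$. In the same double
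limit, \eqref{lipW} and Lemma \ref{cutoff} give
$$
\cW(b_n^r)\leq\int_{\{|x|>r\}}W(|b_n|)+o(1).
$$
On $\{|x|<r\}$ we use the weak lower semicontinuity of the convex integral. Applying
\eqref{scaling} to $b_n^r$ and to $B$, we find
$$
T\geq\cW(B)+T|1-h|^{3/4}\geq T\big(|h|^{3/4}+|1-h|^{3/4}\big).
$$
Hence $h\in\{0,1\}$. If $h=0$, the first inequality gives $\cW(B)=0$, which
contradicts $B\neq0$. Therefore $h=1$ and $\cW(B)=T$.
\end{proof}
\smallskip

\noindent{\bf Proof of Theorem \ref{main2}.} Applied to a minimizing sequence,
{\bf (D)} gives a solution of \eqref{P}. Now let $(u_n)$ be as in the statement and
put $\lambda_n=Q_n^{1/4}$. Choose $\eps_n\to0$ so slowly that the radii $R_n$ given by
Lemma \ref{lemma2} satisfy $R_n/\lambda_n\to0$. Let $b_n$ be the average of
$B_{u_n}(\lambda_n\,\cdot)$ over balls of radius $R_n/\lambda_n$. By \eqref{average}
and \eqref{law}, $H(b_n)\to1$ and $\limsup_n\cW(b_n)\leq T$, so {\bf (D)} applies. The
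fields $B_{u_n}(\lambda_n\,\cdot)$ are bounded in $L^2$ and the averaging radii tend to
zero. After the same translations, they therefore have the same weak limit as $b_n$.
\hfill $\Box$

\end{document}
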